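\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,enumerate}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[colorlinks=true]{hyperref}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand{\G}{\mathsf G}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\K}{\mathcal K}
\newcommand{\N}{\mathcal N}
\newcommand{\E}{\mathbb E}
\newcommand{\Ein}{\operatorname{Ein}}
\newcommand{\cone}{\operatorname{cone}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\ddb}{\partial\bar\partial}

\title{The asymptotic Plateau problem for cyclic surfaces of type $\G_2$}
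\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that a complete cyclic surface for the split real group $\G_2$ is determined by its frontier in the Einstein universe, and that every positive circle is the frontier of such a surface. No group action, regularity or growth condition is assumed. This is the $\G_2$ counterpart of the Cheng--Yau theorem on affine spheres, and it extends Labourie's uniqueness theorem for $\G_2$ to non compact surfaces. The proof is a maximum principle on the product of two surfaces.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Labourie proved in \cite{Lab17} that a Hitchin representation of a closed surface group in a split group of rank 2 preserves a unique minimal surface in the symmetric space. He asked there for an extension to non compact surfaces. In rank at least 3, uniqueness already fails for closed surfaces \cite{SS}.

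For two of the three simple groups of rank 2, the closed case is an instance of a theorem that involves no group action at all. For $\mathsf{SL}(3,\R)$, every properly convex domain carries a unique complete hyperbolic affine sphere, by Cheng and Yau \cite{CY77}. For $\mathsf{SO}_0(2,3)$, every semi-positive loop bounds a unique complete maximal surface, by Labourie, Toulisse and Wolf \cite{LTW}. This article treats the remaining group, the split real form $\G$ of $\G_2$.

The group $\G$ acts on $E=\R^7$, preserving a cross product $\times$ and a quadratic form with four positive and three negative directions. The quadric $\mathbf H=\{\ip pp=-1\}$ has an almost complex structure $J_p=p\times\cdot$, and its boundary is the space $\Ein$ of null rays. A \emph{cyclic surface} is a simply connected spacelike $J$-holomorphic curve in $\mathbf H$ whose second fundamental form is everywhere non zero and timelike. By Baraglia \cite{Bar10,Bar15}, these surfaces correspond to the cyclic $\G$-Higgs bundles, and their Gauss maps are the minimal surfaces considered in \cite{Lab17}. A cyclic surface is \emph{complete} if the metrics defined by its first and second fundamental forms are both complete. Its \emph{frontier} $\partial\Sigma$ is the set of limits of the rays $\R_+x$, as $x$ leaves every compact subset of $\Sigma$.

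\subsection{The Plateau problem}
Our main result is the following.

\begin{theorem}{\sc[Uniqueness]}\label{A}
Two complete cyclic surfaces with the same frontier are equal.
\end{theorem}

A continuous map from the circle to the flag manifold of $\G$ which is positive in the sense of Fock and Goncharov \cite{FG} projects to a curve of null lines in $E$. This curve has two opposite lifts to $\Ein$, which we call \emph{positive circles}.

\begin{theorem}{\sc[Existence]}\label{B}
Every positive circle is the frontier of a unique complete cyclic surface.
\end{theorem}

The solution is stable, even when the circle degenerates.

\begin{theorem}{\sc[Limits]}\label{C}
Let $\Lambda_k$ be positive circles converging in the Hausdorff topology to a set $\Lambda$ which is not orthogonal to any non zero null vector. Then the surfaces bounded by the $\Lambda_k$ converge to a complete cyclic surface, which depends only on $\Lambda$. Every complete cyclic surface is obtained in this way.
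\end{theorem}

\subsection{Invariant surfaces}
Theorem \ref{B} has an immediate consequence.

\begin{corollary}
A subgroup of $\G$ which preserves a positive circle preserves the complete cyclic surface bounded by that circle.
\end{corollary}

This applies to any representation of a Fuchsian group with a continuous equivariant positive circle, whether the quotient surface is closed, has cusps or is of infinite type. In the closed case, Theorem \ref{A} gives a new proof of Labourie's theorem for $\G_2$: the minimal surfaces of a Hitchin representation come from cyclic surfaces whose frontier is, up to sign, the limit circle.

\subsection{Sextic differentials and polygons}
Up to the action of $\G$, an oriented complete cyclic surface amounts to a holomorphic sextic differential on the disk, or a non zero one on the plane (Proposition \ref{approx}). Theorem \ref{A} says that the differential is determined by the frontier. Evans \cite{Eva} showed that a polynomial differential of degree $k$ gives a polygon with $k+6$ vertices. He conjectured that the resulting map between moduli spaces is a homeomorphism onto its image.

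\begin{corollary}
Evans's map from polynomial sextic differentials to polygons is injective.
\end{corollary}

Some questions remain open here. We do not determine the image of this map, as Dumas and Wolf \cite{DW} do for $\mathsf{SL}(3,\R)$. We do not characterise the frontiers of bounded differentials, as in \cite{BH,LT}. Our method is specific to $\G_2$ and says nothing about the injectivity of the immersion of \cite{Lab17} in higher rank.

\subsection{Earlier work and the idea of the proof}
Labourie's argument combines infinitesimal rigidity with Morse theory on Teichm\"uller space, and needs a closed surface. Infinitesimal rigidity has been extended by Collier and Toulisse \cite{CT}, Nie \cite{Nie}, and Li and Zhang \cite{LZ}. Riestenberg and Smillie \cite{RS} solve an asymptotic Dirichlet problem for harmonic maps, in which the conformal structure is prescribed.

We compare two surfaces by a maximum principle on their product, as is done for maximal surfaces in \cite{BS,CTT,LTW}. Those proofs rely on the normal bundle being timelike. In $\mathbf H$ the normal bundle has signature $(2,2)$, and the scalar product of position vectors that they use does not control spacelike separation. We use instead the norm $T(x,y)$ of the projection of a point $x$ of the first surface on the tangent $3$-space of the second surface at $y$. Section \ref{sec:max} shows that $T$ has no local maximum greater than $1$. This rests on the algebra of octonions and on the explicit estimates of Section \ref{sec:est}. Section \ref{sec:comp} shows that the supremum of $T$ is attained after passing to a limit, and a degree argument concludes in Section \ref{sec:final}.

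\section{Cyclic surfaces}

In this section we recall the structure equations, and show that complete cyclic surfaces are limits of those coming from closed surfaces.

\subsection{The Frenet frame}
The space $E$ consists of the imaginary split octonions, and $\ip\cdot\cdot$ is minus the norm form. The trilinear form $\ip{p\times v}w$ is alternating, and
\begin{equation}\label{oct}
p\times(p\times v)=\ip pp v-\ip pv p .
\end{equation}
In particular $p\times(p'\times v)=-p'\times(p\times v)$ when $p,p',v$ are pairwise orthogonal.

Let $\Sigma$ be a cyclic surface with position vector $L$. We use the following description from \cite{Bar10}; see also \cite{CT,Eva}. There is an orthogonal splitting
\[
E=\R L\oplus P_1\oplus P_2\oplus P_3
\]
in which the $P_j$ are $J$-invariant planes, $P_1$ is the tangent plane and $P_2$ is the image of the second fundamental form $\mathrm{II}$. The planes $P_1,P_3$ are positive and $P_2$ is negative. The space $O=\R L\oplus P_1$ is closed under $\times$.

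Given a holomorphic coordinate $z$, a vector $v\in E$ has components $u_0=-\ip vL\in\R$ and $u_1,u_2,u_3\in\C$ in a frame adapted to the splitting. They satisfy
\begin{equation}\label{quad}
\ip vv=-u_0^2+2|u_1|^2-2|u_2|^2+2|u_3|^2
\end{equation}
and, for suitable unitary connections $\nabla$,
\begin{equation}\label{frenet}
\begin{aligned}
\partial u_0&=\sqrt2\,\alpha u_1, &
\nabla u_1&=\beta u_2\,dz+\sqrt2\,\alpha u_0\,d\bar z,\\
\nabla u_2&=\zeta\,dz+\beta u_1\,d\bar z,\qquad &
\nabla u_3&=\delta\bar u_2\,dz+\alpha u_2\,d\bar z .
\end{aligned}
\end{equation}
Here $\alpha,\beta>0$, $\delta\in\C$, and $\zeta=\alpha u_3+\delta\bar u_3$. The frame at $x$ is sent to a fixed frame by some $g_x\in\G$. We put
\[
\|v\|_x^2=\|g_xv\|^2=u_0^2+2|u_1|^2+2|u_2|^2+2|u_3|^2 .
\]

Write $a=\alpha^2$, $b=\beta^2$, $d=|\delta|^2$. The integrability conditions of \eqref{frenet} say that $q=\alpha^3\beta^2\delta\,dz^6$ is holomorphic and that
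\begin{equation}\label{toda}
\ddb\log a=2a-b,\qquad \ddb\log b=2b-3a-d .
\end{equation}
Conversely, a solution determines a cyclic surface up to $\G$. The induced metric is $4a|dz|^2$, with curvature $-1+b/2a$ and Laplacian $\Delta=a^{-1}\ddb$. Completeness means that $a|dz|^2$ and $b|dz|^2$ are both complete.

We write $U_v$ for $u_0$ seen as a function on $\Sigma$. Then
\[
\Delta U_v=2U_v,\qquad |\nabla U_v|^2=2|u_1|^2 .
\]

\subsection{Complete surfaces}
The notion of completeness and the next two statements follow the pattern of Li and Mochizuki's work in type $\mathsf A$ \cite{LM}. We use the maximum principles of Omori--Yau and Cheng--Yau \cite{CY75}, on a complete surface with curvature bounded below. The second one says that a function $F$ with $\Delta F\geq Ce^{\epsilon F}$ wherever $F$ is large, for some $C,\epsilon>0$, is bounded above.

\begin{proposition}\label{pinch}
On a complete cyclic surface,
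\[
d\leq a,\qquad \tfrac53a\leq b\leq2a .
\]
If $d=a$ at one point, then $b=2a=2d$ everywhere.
\end{proposition}

\begin{proof}
By \eqref{toda}, both metrics have curvature bounded below, and
\[
\ddb\log(d/a)=2(d-a),\qquad \ddb\log(b/a)=3b-5a-d .
\]
The maximum principles for $a|dz|^2$ give $d\leq a$, and then $b\leq 2a$. For $b|dz|^2$, applied to $\log(a/b)$, they give $5a\leq3b$. If $d=a$ somewhere, the strong maximum principle gives $d\equiv a$. Then $b\geq2a$, by the Omori--Yau principle at the infimum of $b/a$.
\end{proof}

So the curvature lies in $[-\frac16,0]$, and $\log\|v\|_x$ is uniformly Lipschitz in $x$. Elliptic estimates bound all derivatives of the structure equations. Thus a sequence of pointed complete cyclic surfaces $(\Sigma_k,x_k)$, with $g_{x_k}$ bounded, has a subsequence converging smoothly on balls to a complete cyclic surface. To \emph{take a limit at $x_k$} means to apply $g_{x_k}$ and extract such a subsequence.

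\subsection{Approximation by closed surfaces}\label{closed}
We use the following known facts.
\begin{enumerate}[(i)]
\item For a closed hyperbolic Riemann surface $S$ and a holomorphic sextic differential $q$, equations \eqref{toda} have a solution on $S$ depending continuously on $q$. The associated cyclic surface, which we call \emph{cocompact}, is equivariant under a Hitchin representation. This representation is Fuchsian when $q=0$ \cite{Hit,Bar15}.
\item Every Hitchin representation in $\G$ arises from some $(S,q)$ \cite{Lab08}.
\item Such a representation is Hitchin in $\mathsf{SL}(E)$, hence Anosov. Its limit curve in $\mathbf P(E)$ is convex, consists of pairwise non orthogonal null lines, and varies continuously with the representation \cite{Lab06,FG,GW}.
\end{enumerate}

\begin{proposition}\label{approx}
Let $q$ be a holomorphic sextic differential on the disk, or a non zero one on $\C$. Then \eqref{toda} has a unique complete solution. Every complete cyclic surface arises in this way and is a limit of cocompact ones.
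\end{proposition}

\begin{proof}
Given two complete solutions, put
\[
F_1=\log\frac{a'^2b'}{a^2b},\qquad F_2=\log\frac{a'^3b'^2}{a^3b^2}.
\]
Then
\[
\Delta F_1=e^{2F_1-F_2}-1-\tfrac da(e^{-F_2}-1),\qquad
\Delta F_2=\tfrac ba(e^{2F_2-3F_1}-1)-2\tfrac da(e^{-F_2}-1).
\]
By Proposition \ref{pinch}, $F_1$ and $F_2$ differ from $3\log(a'/a)$ and $5\log(a'/a)$ by bounded functions. So they are bounded above, with suprema $M_1$ and $M_2$. The Omori--Yau principle gives $2M_1\leq\max(M_2,0)$, and $2M_2\leq3M_1$ if $M_2>0$. Hence $M_1,M_2\leq0$. By symmetry, the two solutions agree.

For existence, let $D_k$ be the unit disk in the first case and the disk of radius $k$ in the second. Take Poincar\'e series of Taylor polynomials of $q$, over sufficiently deep finite index subgroups of a cocompact Fuchsian group of $D_k$. We obtain cocompact differentials $q_k$ on $D_k$ converging locally uniformly to $q$.

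The corresponding solutions satisfy $\ddb\log(a^2b)=a-d$. With Proposition \ref{pinch} and the Ahlfors--Schwarz lemma, this bounds $a_k$ above on compact sets. Moreover $4a_k^6\geq|q_k|^2$, and by Yau's Schwarz lemma $a_k|dz|^2$ dominates a fixed multiple of the hyperbolic metric of $D_k$. By the Harnack inequality, a subsequence converges to a solution. On the disk it is complete, by the last bound. On $\C$, it embeds holomorphically and isometrically in the limit of the pointed cocompact surfaces. That limit is a plane or a disk, so the embedding is onto and the solution is complete.

Finally, a complete surface is not a sphere, since its curvature is non positive. The case $q=0$ on $\C$ is excluded by the Ahlfors--Schwarz lemma for $a^2b$.
\end{proof}

\section{A priori estimates}\label{sec:est}

We now bound the components of the points of a surface, and of its frontier, in the frame at another point. The constants matter.

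\subsection{First order identities}
When $u_0>0$, put $r_j=2|u_j|^2/u_0^2$. Then $r_1=|\nabla\log U_v|^2$, and for a null vector \eqref{quad} reads
\begin{equation}\label{null}
r_2=r_1+r_3-1 .
\end{equation}
From \eqref{frenet}, at a critical point of $2|u_1|^2-\psi(u_0)$ where $u_1\neq0$,
\begin{equation}\label{crit1}
2|u_2|^2=\tfrac ab\,\big(\psi'(u_0)-2u_0\big)^2 .
\end{equation}
Similarly, at a critical point of $r_3$,
\begin{equation}\label{crit3}
\bar u_2\,\zeta\,u_0=2\sqrt2\,\alpha\,|u_3|^2u_1 .
\end{equation}

\begin{lemma}{\sc[Gap]}\label{gap}
Let $v$ be null, with $U_v>0$ on a complete cyclic surface. Then $r_1$ has no critical value in $(1,\frac{17}{12})$.
\end{lemma}

\begin{proof}
At such a point \eqref{crit1} gives $r_2=4\frac ab(r_1-1)^2$. By \eqref{null}, $r_3=(r_1-1)\big(4\frac ab(r_1-1)-1\big)$. As $r_3\geq0$, we get $r_1-1\geq b/4a\geq\frac5{12}$.
\end{proof}

\begin{definition}
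Let $\K(\Sigma)$ be the closed convex cone of vectors satisfying
\[
|u_1|\leq u_0,\qquad |u_2|\leq u_0,\qquad \sqrt2\,|u_3|\leq u_0
\]
at every point of $\Sigma$. Let $\N(\Sigma)$ be the set of non zero null vectors of $\K(\Sigma)$ such that $r_1\geq\frac{17}{12}$ everywhere. We say that $\Sigma$ \emph{spans} a closed set $\Lambda\subset\Ein$ if $\Lambda\subset\N(\Sigma)$ and $\Sigma$ lies in the closed convex cone $\cone\Lambda$.
\end{definition}

For $v\in\K(\Sigma)$ we have
\begin{equation}\label{norm}
U_v(x)\leq\|v\|_x\leq\sqrt6\,U_v(x).
\end{equation}
It follows that spanning is preserved under limits of pointed surfaces and Hausdorff limits of sets. We shall also use a consequence of \eqref{quad}: if $v\in\K(\Sigma)$ and $\ip vv=-1$, then
\begin{equation}\label{small}
2|u_2|^2=1-u_0^2+2|u_3|^2\leq1\quad\text{wherever }u_1=0 .
\end{equation}

\subsection{The main estimate}

\begin{proposition}\label{main}
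A complete cyclic surface $\Sigma$ is properly embedded and spans its frontier. Moreover, for $x\in\Sigma$, the function $u=U_{L(x)}$ satisfies
\begin{equation}\label{two}
u\geq\cosh\dist(x,\cdot),\qquad |\nabla u|^2\geq u^2-1+\tfrac5{12}(u-1)^2 .
\end{equation}
\end{proposition}

\begin{proof}
We first treat cocompact surfaces, by continuity along the path $\Sigma_t$ associated with $(S,tq)$, $t\in[0,1]$. The surface $\Sigma_0$ has curvature $-\frac16$. Its limit curve lifts to a circle $\Lambda_0\subset\Ein$ such that, for $\xi\in\Lambda_0$, the function $U_\xi$ is a Poisson kernel to the power $-3$. In particular $r_1=\frac32$. By (iii), the lift extends to a continuous family of invariant circles $\Lambda_t$, in which distinct points have negative scalar product. The space of pairs (point of $\Sigma_t$, point of $\Lambda_t$) is compact modulo the group.

\emph{Step 1: $U_\xi>0$ for $\xi\in\Lambda_t$.} This condition is open in $t$. It is also closed. Indeed, if $U_\xi\geq0$ vanishes somewhere, it vanishes identically by the strong maximum principle. Then $\xi\in P_3$, which is impossible for a null vector.

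So $\Sigma_t$ avoids every hyperplane $\xi^\perp$. By the Anosov property, $L$ extends continuously at infinity, locally uniformly in $t$, and $\partial\Sigma_t=\Lambda_t$. If $-\ip w\cdot$ is positive on $\Lambda_t$, then $U_w\to+\infty$, so $U_w\geq0$ by the maximum principle. Hence $\Sigma_t\subset\cone\Lambda_t$.

\emph{Step 2: $\Lambda_t\subset\N(\Sigma_t)$.} The minimum of $r_1$ over all pairs is continuous in $t$ and equals $\frac32$ at $t=0$. By Lemma \ref{gap}, it is at least $\frac{17}{12}$ for all $t$.

At a positive maximum of $r_3$, \eqref{crit3} and $|\zeta|\leq2\alpha|u_3|$ give $r_2\geq r_1r_3$. By \eqref{null}, this means $(r_1-1)(r_3-1)\leq0$. So $r_3\leq1$ everywhere, and therefore $r_2\leq r_1$. At a maximum of $r_1$, \eqref{crit1} gives $2(r_1-1)^2\leq r_2\leq r_1$, whence $r_1\leq2$.

\emph{Step 3: the inequalities \eqref{two}.} Where $u>1$, put
\[
R=\frac{|\nabla u|^2-u^2+1}{(u-1)^2}=\frac{2|u_2|^2-2|u_3|^2}{(u-1)^2}.
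\]
If $z(x)=0$, then \eqref{frenet} gives $u-1\sim2a|z|^2$, $2|u_2|^2\sim ab|z|^4$ and $u_3=O(|z|^3)$. So $R\to b/4a\geq\frac5{12}$ at $x$. At infinity, $\liminf R\geq\frac5{12}$ by Steps 1 and 2. Both statements are locally uniform in $t$ and uniform in $x$.

Suppose that $u>1$ and $R>0$ away from $x$. We claim that $R\geq\frac5{12}$. Otherwise $R$ attains a minimum $\kappa\in(0,\frac5{12})$. There, \eqref{crit1} gives $2|u_2|^2=4\frac ab\kappa^2(u-1)^2$, while $2|u_2|^2\geq\kappa(u-1)^2$. So $\kappa\geq b/4a$, a contradiction. Following the gradient of $\operatorname{arcosh}u$ downwards then gives $u\geq\cosh\dist(x,\cdot)$.

Hence the set of $t$ for which \eqref{two} holds for all $x$ is open and closed. For $t=0$ we have $u=\frac12(5h^3-3h)$ with $h=\cosh(\dist/\sqrt6)$, and
\[
|\nabla u|^2-u^2+1=\tfrac58(h^2-1)^2(5h^2+1).
\]
So the set contains $0$, and is all of $[0,1]$.

\emph{Step 4: the general case.} By Proposition \ref{approx}, \eqref{two} and the inclusion $\Sigma\subset\K(\Sigma)$ hold on every complete surface. The first inequality in \eqref{two} shows that $L$ is a proper embedding. Frontier rays are therefore null and belong to $\K(\Sigma)$. By the second inequality they belong to $\N(\Sigma)$. The maximum principle gives $\Sigma\subset\cone\partial\Sigma$, as in Step 1.
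\end{proof}

\subsection{A Poisson representation}

\begin{lemma}\label{poisson}
Let $y$ be a point of a complete cyclic surface $\Sigma$. There is a compactly supported positive measure $\nu$ on pairs $(p,\omega)$, where $p\in\cone\Sigma\setminus\{0\}$ and $\omega\in P_1(y)^*$ with $|\omega|^2\leq\frac83$, such that
\[
L(y)=\int p\,d\nu,\qquad Y=\int\omega(Y)\,p\,d\nu\quad\text{for all }Y\in P_1(y).
\]
\end{lemma}

\begin{proof}
We first derive a Li--Yau type bound. Let $U>0$ solve $\Delta U=2U$ on $\Sigma$, and put $r=|\nabla\log U|^2$. By the local gradient estimate of \cite{CY75}, $r$ is bounded. After taking a limit we may assume that it attains its supremum. There, $\nabla\log U$ is in the kernel of the Hessian of $\log U$, whose trace is $2-r$. Bochner's formula gives $(2-r)^2\leq r/6$, so $r\leq\frac83$.

Now let $\mathcal P_k$ be the Poisson kernel of $\Delta-2$ on the ball $B_k$ of radius $k$ about $y$. By the local gradient estimate and the previous bound, $|d_y\log\mathcal P_k(\cdot,z)|^2\leq\frac83+o(1)$, uniformly in $z\in\partial B_k$. Write $L=\int_{\partial B_k}\mathcal P_k(\cdot,z)L(z)\,dz$ and differentiate at $y$. Normalise $p=L(z)$ so that $U_p(y)=1$, and take a weak limit of the resulting probability measures, using \eqref{norm}.
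\end{proof}

\section{Compactness}\label{sec:comp}

This section shows that a surface cannot escape to infinity while its frontier stays non degenerate. We then deduce that two surfaces spanning the same set are at bounded distance from each other.

\subsection{Base points}

\begin{proposition}\label{base}
Let $\Sigma_k$ be complete cyclic surfaces. Let $\xi^1_k,\dots,\xi^N_k\in\N(\Sigma_k)$ converge to vectors $\xi^1,\dots,\xi^N$ whose common orthogonal contains no non zero null vector. Then there are $x_k\in\Sigma_k$ such that $g_{x_k}$ is bounded.
\end{proposition}

\begin{proof}
If $g_k\to\infty$ in $\G$ and $g_k/\|g_k\|\to\pi$, then both $\ip\cdot\cdot$ and $\times$ vanish on the image of $\pi$. The same holds for its adjoint $\lim g_k^{-1}/\|g_k\|$, so $(\ker\pi)^\perp$ is non zero and isotropic. Thus $\pi$ cannot kill all the $\xi^i$. It follows that $\max_i\|g\xi^i_k\|$ is comparable to $\|g\|$, uniformly in $g\in\G$ and in $k$ large.

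By \eqref{norm}, $U_k=\sum_iU_{\xi_k^i}$ is then comparable to $\|g_x\|$, and in particular is bounded away from zero. Since $\Sigma_k$ is complete, there are points $x_k$ where $|\nabla\log U_k|\leq1/k$.

Suppose that $g_{x_k}$ is unbounded. Take a limit $(\Sigma,x)$ at $x_k$, with $g_{x_k}/\|g_{x_k}\|\to\pi$. Let $\eta^i$ be the non zero vectors among the $\pi\xi^i$. They belong to $\N(\Sigma)$ and have zero scalar and cross products. Their sum $\eta$ is null, and has $u_1=0$ at $x$. Since each $\eta^i$ has $u_1\neq0$, the $\eta^i$ are not all proportional.

By \eqref{null}, $r_3(\eta)\geq1$ at $x$. So each $\eta^i$ has $r_3=1$ at $x$, and the numbers $u_3(\eta^i)$ have the same argument. For each $\eta^i$, the point $x$ is a maximum of $r_3$, at which $|u_2|=|u_1|\neq0$. Equation \eqref{crit3} gives $|\zeta|=2\alpha|u_3|$, that is $\delta\bar u_3=\alpha u_3$.

By Proposition \ref{pinch}, $\Sigma$ is flat. We may take $\Sigma=\C$, $x=0$, $\alpha=\delta=1$ and $\beta=\sqrt2$. Then each $u_3(\eta^i)$ is real at $x$. With $\epsilon=e^{i\pi/3}$ and $f_j=2\sqrt2\re(\epsilon^jz)$, the solutions of \eqref{frenet} are given by
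\[
u_0=\sum_{j=1}^6c_je^{f_j},\qquad \sqrt2\re u_3=\sum_{j=1}^6(-1)^jc_je^{f_j},\qquad \operatorname{Im}u_3=c_0 .
\]
The $c_j$ are coordinates in a weight basis for the split torus of $\G$ defined by the translations of $\C$. For each $\eta^i$ we have $c_0=0$, and $c_j\geq0$ because $u_0>0$. The equality $r_3=1$ then shows that all the $\eta^i$ lie in the span of the even weight vectors, or all in the span of the odd ones. These two spaces are the standard representation of $\mathsf{SL}(3,\R)\subset\G$ and its dual. On each of them, independent vectors have non zero cross product. This is a contradiction.
\end{proof}

\subsection{Two surfaces spanning the same set}
Let $\Sigma$ and $\Sigma'$ be complete cyclic surfaces. Primes denote the objects attached to $\Sigma'$. For $x\in\Sigma$ and $y\in\Sigma'$, let $u_j=u_j(x,y)$ be the components of $L(x)$ in the frame at $y$. With $\Pi'$ the orthogonal projection on $O'(y)$, we define
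\begin{equation}\label{T}
T(x,y)=-\ip{\Pi'L(x)}{L(x)}=u_0^2-2|u_1|^2=1+2|u_3|^2-2|u_2|^2 .
\end{equation}

\begin{proposition}\label{far}
Suppose that $\Sigma$ and $\Sigma'$ span the same set $\Lambda$. There is a constant $C$ with the following properties.
\begin{enumerate}
\item For every $x\in\Sigma$ there is $x'\in\Sigma'$ such that $\|\cdot\|_x$ and $\|\cdot\|_{x'}$ agree up to a factor $C$. The functions $U_{L(x)}$ and $U_{L'(x')}$ on $\Sigma'$ also agree up to a factor $C$.
\item If $u_0(x,y)\geq C$, then $T(x,y)\leq-\frac14u_0^2$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $x_k\in\Sigma$. Take a limit at $x_k$, with $g_{x_k}\Lambda\to\Lambda_\infty$. The limit surface spans $\Lambda_\infty$, so the linear span of $\Lambda_\infty$ contains $O\oplus P_2$. Its orthogonal lies in $P_3$ and is definite. Proposition \ref{base}, applied to $g_{x_k}\Sigma'$, gives points $x_k'$ with $g_{x'_k}g_{x_k}^{-1}$ bounded. This proves the comparison of norms. Since $\Sigma'\subset\K(\Sigma)\cap\K(\Sigma')$, the comparison of functions follows from \eqref{norm}.

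Suppose now that $u_0(x_k,y_k)\to\infty$. Take a limit $\Sigma_\infty$ of $\Sigma'$ at $y_k$. Let $\eta_0$ and $\eta_1$ be limits of $g_{y_k}L'(x_k')$ and $g_{y_k}L(x_k)$, both divided by $u_0(x_k,y_k)$. They are non zero vectors of $\K(\Sigma_\infty)$, and $U_{\eta_0}/U_{\eta_1}$ is bounded above and away from zero. The scalar products between $L(x_k)$ and $L'(x_k')$ are bounded. So all the vectors $\eta_\theta=(1-\theta)\eta_0+\theta\eta_1$ are null.

Let $m(\theta)$ be the infimum of $r_1(\eta_\theta)$ over $\Sigma_\infty$. The gradient of $\log U_{\eta_\theta}$ is a convex combination of the gradients for $\theta=0$ and $\theta=1$. Its weights are Lipschitz in $\theta$, uniformly on $\Sigma_\infty$. Hence $m$ is continuous on $[0,1]$. By \eqref{two}, $m(0)\geq\frac{17}{12}$. Lemma \ref{gap}, applied in a further limit where the infimum is attained, shows that $m$ avoids $(1,\frac{17}{12})$. So $m(1)\geq\frac{17}{12}$. Along the subsequence, $T/u_0^2$ therefore tends to a limit which is at most $-\frac5{12}$. This proves (2).
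\end{proof}

\section{The maximum principle}\label{sec:max}

This section is devoted to the following statement.

\subsection{The statement}

\begin{theorem}{\sc[Maximum principle]}\label{max}
Let $\Sigma,\Sigma'$ be complete cyclic surfaces with $\Sigma\subset\K(\Sigma')$ and $\Sigma'\subset\K(\Sigma)$. Let $(x,y)$ be a local maximum of $T$.
\begin{enumerate}
\item We have $T(x,y)\leq1$.
\item If $T(x,y)=1$ and $u_2(x,y)=0$, then $L(x)=L'(y)$ or $O(x)=O'(y)$.
\end{enumerate}
\end{theorem}

Throughout, we suppose that $T(x,y)=c^2$ with $c\geq1$. We put $s=\sqrt{c^2-1}$ and $v=L(x)$, and write $\Pi'v=cv'$, so that $\ip{v'}{v'}=-1$. Let $z$ be a coordinate on $\Sigma'$ centred at $y$. The coefficients $\alpha,\beta,\zeta$ in the next subsection refer to $\Sigma'$.

\subsection{The second variation}
By \eqref{frenet},
\begin{equation}\label{dT}
\partial_zT=-2\beta\,u_2\bar u_1 .
\end{equation}
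We first check that $u_2=0$ at $(x,y)$, which is assumed in (2). If $u_2\neq0$, then $u_1=0$. In that case $|\partial_z^2T|=2\sqrt2\,\alpha\beta u_0|u_2|$ and $\partial_z\partial_{\bar z}T=-2\beta^2|u_2|^2$. At a maximum the first quantity is at most the absolute value of the second. This forces $|u_2|\geq(\sqrt2\alpha/\beta)u_0\geq1$, which contradicts \eqref{small}.

Let $M:P_1(x)\to P_2'(y)$ be the orthogonal projection. We give $P_2'$ the Euclidean structure $-\ip\cdot\cdot$.

\begin{lemma}\label{second}
There is a trace-free quadratic form $\Theta$ on $P_2'$ such that, for all $X\in P_1$ and $Z\in P'_2$,
\begin{equation}\label{hess}
c^2|X|^2-\ip{\Pi'X}X-c\ip{v'}{\mathrm{II}(X,X)}+2Z\cdot MX-|Z|^2-\Theta(Z)\leq0 .
\end{equation}
\end{lemma}

\begin{proof}
We have $L(\exp_xX)=v+X+\frac12\big(|X|^2v+\mathrm{II}(X,X)\big)+O(|X|^3)$. So the first three terms of \eqref{hess} are the quadratic part of $T(\exp_xX,y)$. It remains to integrate \eqref{dT} in $z$. Write $u_2(X)$ for the component of the vector $X$ at $y$.

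If $u_1\neq0$, then $u_2=u_2(X)+\zeta z+\beta u_1\bar z$ to first order. In the variable $Y=\beta\bar u_1z$ we get, to leading order,
\begin{equation}\label{dY}
\partial_YT=-2\big(u_2(X)+\bar Y+\theta Y\big)
\end{equation}
for some $\theta\in\C$.

If $u_1=0$, give $z$ weight $1$ and $X$ weight $2$. Then $\bar u_1=\sqrt2\alpha u_0z$ to leading order. The part of $T$ of weight $3$ is a multiple of $\re(\zeta z^3)$, so $\zeta=0$. By \eqref{frenet}, the part of $u_2$ of weight $2$ is then $u_2(X)+\bar Y+\theta Y$ for some $\theta$, where $Y=\alpha\beta u_0z^2/\sqrt2$. So \eqref{dY} holds again.

In both cases, the leading terms of $T$ that involve $Y$ are
\[
-4\re\big(Yu_2(X)\big)-2|Y|^2-2\re(\theta Y^2).
\]
Identify $P_2'$ isometrically with $\C$ by $\sqrt2u_2$, and put $Z=-\sqrt2\,\bar Y$.
\end{proof}

Let $m_1,m_2$ be the singular values of $M$. Take $Z=\frac12(m_1+m_2)AX$, where $A$ is the isometry in a polar decomposition of $M$, and sum \eqref{hess} over an orthonormal basis $(X_i)$ of $P_1$. Since $\mathrm{II}$ and $\Theta$ are trace-free,
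\begin{equation}\label{trace}
2c^2-\sum_i\ip{\Pi'X_i}{X_i}+\tfrac12(m_1+m_2)^2\leq0 .
\end{equation}

\subsection{The equality case}
We prove (2). Here $c=1$ and $v=v'\in O'$, so $J=v\times\cdot$ preserves $O'$ and $O'^\perp$. The projection $X\mapsto X^\perp$ from $P_1$ to $O'^\perp$ commutes with $J$. Hence $\ip{X^\perp}{X^\perp}=-\lambda|X|^2$ for a constant $\lambda$.

Inequality \eqref{trace} says that $(m_1+m_2)^2\leq4\lambda$. On the other hand, $|MX|^2=\lambda|X|^2+|X_3|^2$, where $X_3$ is the component of $X$ along $P_3'$. It follows that $X_3=0$ for all $X$.

If $\lambda=0$, then $P_1\subset O'$, so $O=O'$. If $\lambda>0$, then $P_2'$ is invariant under $v\times\cdot$. Write $v=u_0L'+w$ with $w\in P_1'$. Then $w\times\cdot$ preserves $P_2'$. By \eqref{oct}, if $w\neq0$ this map sends negative vectors of $w^\perp$ to positive ones. So $w=0$ and $v=L'$.

\subsection{The tangent planes}
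We turn to (1), and suppose from now on that $c>1$. Since $u_2=0$, we have $v=cv'+sw$, with $w$ a unit vector of $P_3'$. Write
\[
L'=v'\cosh t+e\sinh t,\qquad t\geq0,\qquad \sigma=\sinh^2t,
\]
with $e$ a unit vector of $O'\cap v'^\perp$. Put
\[
f=v'\times e,\qquad n=v'\times w,\qquad \hat e=w\times e,\qquad \hat f=w\times f .
\]
By \eqref{oct}, $(v',e,f,w,n,\hat e,\hat f)$ is an orthonormal basis of $E$, whose negative vectors are $v'$, $\hat e$ and $\hat f$. The plane $P_1'$ is spanned by $e'=v'\sinh t+e\cosh t$ and $f$. The plane $P_3'$ is spanned by $w$ and $L'\times w=n\cosh t-\hat e\sinh t$. So $P_2'$ is spanned by $\hat e\cosh t-n\sinh t$ and $\hat f$.

As $T$ is critical in $x$, the plane $P_1$ is orthogonal to $v'$, hence to $w$. Being $J$-invariant, it is also orthogonal to $v\times w=cn$. Thus every $X\in P_1$ can be written
\[
X=\ell_1(X)e+\ell_2(X)f+\hat\ell_1(X)\hat e+\hat\ell_2(X)\hat f ,
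\]
and then
\begin{equation}\label{PM}
\ip{\Pi'X}X=\ell_1^2+\ell_2^2=|X|^2+\hat\ell_1^2+\hat\ell_2^2,\qquad MX=(\hat\ell_1\cosh t,\hat\ell_2).
\end{equation}

Identify $P_1^*$ isometrically with $\C$, so that $\ell\circ J=i\ell$. Computing $J=c\,v'\times{}+s\,w\times{}$ in the basis above gives
\[
i\ell_1=-c\ell_2+s\hat\ell_1,\qquad i\ell_2=c\ell_1+s\hat\ell_2 .
\]
Put $p_\pm=\frac12(\ell_1\pm i\ell_2)$, $\hat p_\pm=\frac12(\hat\ell_1\pm i\hat\ell_2)$ and $\kappa=s/(c+1)$. These relations become $\hat p_+=-i\kappa p_+$ and $p_-=-i\kappa\hat p_-$.

Let $\mu=|p_+|$ and $\hat\mu=|\hat p_-|$. The trace of the first identity in \eqref{PM} gives $(1-\kappa^2)(\mu^2-\hat\mu^2)=1$, that is
\[
\mu^2-\hat\mu^2=\tfrac12(c+1).
\]
Since $\ell_1=p_++p_-$ and $\hat\ell_2=-\kappa p_+-\kappa^{-1}p_-$, we deduce
\[
|\ell_1|^2-|\hat\ell_2|^2=1=|\ell_2|^2-|\hat\ell_1|^2 .
\]
Let $D=|\hat\ell_1\wedge\hat\ell_2|=|\hat\mu^2-\kappa^2\mu^2|$. Then \eqref{trace} reads
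\begin{equation}\label{key}
4s^2+2D\cosh t\leq|\hat\ell_2|^2+(1-\sigma)|\hat\ell_1|^2 .
\end{equation}
In particular $4s^2\leq2(\hat\mu^2+\kappa^2\mu^2)-2D\leq4\kappa^2\mu^2$. Therefore
\begin{equation}\label{tilt}
\mu\geq c+1,\qquad D\geq\frac{2\mu^2}{c+1}-\frac{c+1}2\geq\frac32(c+1)>3 .
\end{equation}
So the two tangent planes are strongly tilted with respect to each other. We now show that the a priori estimates forbid this.

\subsection{A covariance inequality}
Apply Lemma \ref{poisson} to $\Sigma'$ at $y$. Each $p$ lies in $\cone\Sigma'\subset\K(\Sigma)$. So the covector $\phi=d_x\log U_p\in P_1^*$ satisfies $|\phi|^2\leq2$. Put $\omega_1=\omega(e')$ and $\omega_2=\omega(f)$.

Let $\E$ be the expectation for the probability measure $U_p(x)\,d\nu/(c\cosh t)$. Pairing the formulas of Lemma \ref{poisson} with $v$ and with $X\in P_1$ gives $\E\,\omega_1=\tanh t$, $\E\,\omega_2=0$ and
\begin{equation}\label{moments}
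\E\,\phi=-\frac{\tanh t}c\,\ell_1,\qquad \E(\omega_1\phi)=-\frac{\ell_1}c,\qquad \E(\omega_2\phi)=-\frac{\ell_2}{c\cosh t}.
\end{equation}
Apply the Cauchy--Schwarz inequality to the covariance of $\phi$ with each $\omega_i$, and add. We obtain
\[
\frac{|\ell_1|^2}{c^2(1+\sigma)^2}+\frac{|\ell_2|^2}{c^2(1+\sigma)}\leq\Big(\frac83-\frac\sigma{1+\sigma}\Big)\Big(2-\frac{\sigma\,|\ell_1|^2}{c^2(1+\sigma)}\Big),
\]
which simplifies to
\begin{equation}\label{cov}
(5\sigma+3)|\ell_1|^2+3|\ell_2|^2\leq2(5\sigma+8)\,c^2 .
\end{equation}

\subsection{End of the proof}
We distinguish two cases.

\subsubsection{First case: $\sigma\geq\frac25$}
Then $1-\sigma\leq3/(5\sigma+3)$ and $2(5\sigma+8)\leq4(5\sigma+3)$. By \eqref{cov}, the right hand side of \eqref{key} is at most $4c^2-1$. So $2D\leq3$, which contradicts \eqref{tilt}.

\subsubsection{Second case: $\sigma\leq\frac25$}
Since $|(\omega_1+i\omega_2)\phi|\leq4/\sqrt3$ and $|p_-|\leq\mu$, \eqref{moments} gives
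\[
2\mu\leq|(\cosh t+1)p_++(\cosh t-1)p_-|=|\ell_1\cosh t+i\ell_2|\leq\tfrac4{\sqrt3}\,c\cosh t .
\]
So $\mu^2\leq\frac{28}{15}c^2<2c^2$. As $\mu\geq c+1$, we get $c>2$.

Next, $\tanh^2t\leq\frac27<\frac38$. Lemma \ref{poisson} therefore gives
\[
v'=L'\cosh t-e'\sinh t=\cosh t\int(1-\omega_1\tanh t)\,p\,d\nu\ \in\ \K(\Sigma).
\]
In the frame of $\Sigma$ at $x$, the vector $v'$ has $u_1=0$, so it has $2|u_2|^2\leq1$ by \eqref{small}. By \eqref{frenet} for $\Sigma$ and Proposition \ref{pinch},
\[
|\ip{v'}{\mathrm{II}(X,X)}|\leq\sqrt{b/2a}\;|u_2|\,|X|^2\leq|X|^2/\sqrt2 .
\]

Since $\Theta$ is trace-free, and $M$ is either onto or has a kernel, there is a unit vector $X$ with $\Theta(MX)\leq0$. Take $Z=MX$ in \eqref{hess}. By \eqref{PM}, $|MX|^2\geq\ip{\Pi'X}X-1$. So \eqref{hess} yields
\[
c^2-1-c/\sqrt2\leq0 ,
\]
which is false for $c>2$. This proves Theorem \ref{max}.\qed

\section{The final argument}\label{sec:final}

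\subsection{Uniqueness}
By Proposition \ref{main}, Theorem \ref{A} is a special case of the following.

\begin{theorem}\label{unique}
Two complete cyclic surfaces $\Sigma,\Sigma'$ spanning the same set are equal.
\end{theorem}

\begin{proof}
We have $\Sigma\subset\K(\Sigma')$ and $\Sigma'\subset\K(\Sigma)$. By Proposition \ref{far}, $T$ is bounded above. Suppose that $\sup T>1$, and let $(x_k,y_k)$ be a maximising sequence. Then $u_0(x_k,y_k)$ is bounded. By Proposition \ref{far} and \eqref{two}, so is $\dist(x_k',y_k)$, and hence so is $g_{x_k}g_{y_k}^{-1}$. After applying $g_{y_k}$, the two pointed surfaces subconverge. The limit pair satisfies the hypotheses of Theorem \ref{max}, and its function $T$ has a maximum greater than $1$. This is a contradiction, so $T\leq1$.

Fix $x\in\Sigma$ and a global coordinate on $\Sigma'$. By Proposition \ref{far} and \eqref{two}, the functions $u_0(x,\cdot)$ and $-T(x,\cdot)$ tend to $+\infty$. By \eqref{T}, neither $u_1$ nor $u_2$ vanishes outside a compact set. By \eqref{frenet} and \eqref{dT}, neither function has a critical point there. So both gradients have index $1$ at infinity. In other words, $u_1$ and $u_2\bar u_1$ both have winding number $-1$.

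Hence $u_2$ has winding number $-2$, and vanishes at some $y$. There $T=1+2|u_3|^2$, so $T(x,y)=1$ and $(x,y)$ is a maximum. By Theorem \ref{max}, $L(x)=L'(y)$ or $O(x)=O'(y)$.

The maps $O$ and $O'$ are immersions into the Grassmannian of $3$-spaces. The line $\R L$ is the common kernel of the derivatives of $O$, seen as linear maps from $O$ to $O^\perp$. By Baire's theorem, either $\Sigma$ and $\Sigma'$ share an open piece, or the images of $O$ and $O'$ do. In the second case $L=\pm L'$ on that piece, and the sign is $+$ because $u_0>0$. So the two surfaces share an open piece in either case. Being connected, real analytic and properly embedded, they are equal.
\end{proof}

\subsection{Existence}
Call \emph{Hitchin circle} the frontier of a cocompact cyclic surface. By (ii) and Step 1 of Proposition \ref{main}, these are the lifts of the limit curves of Hitchin representations. They are positive circles \cite{FG}.

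\begin{lemma}\label{dense}
Every positive circle $\Lambda$ is a Hausdorff limit of Hitchin circles, and distinct points of $\Lambda$ have negative scalar product.
\end{lemma}

\begin{proof}
We first show that every positive $m$-tuple of flags lies, in the same cyclic order, on the limit curve of a Hitchin representation. Take an ideal triangulation of a surface of large genus with one hole, and a subtree with $m-2$ vertices in the dual graph. It lifts to a triangulated $m$-gon in the universal cover.

By \cite[\S6]{FG}, positive framed local systems are freely parametrised by positive configurations attached to the triangles and positive diagonal elements attached to the edges. We choose those of the $m$-gon so as to realise the given tuple. We choose the remaining diagonal elements far in the dominant cone, so that the boundary holonomy is loxodromic and the framing consists of its attracting flags. Doubling along the boundary (\cite[\S7]{FG}, see also \cite[\S9]{LMc}) gives a Hitchin representation of a closed surface group. Its limit curve passes through these flags.

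Now parametrise $\Lambda$ by $\xi$. Its image in $\mathbf P(E)$ is a convex curve of pairwise non orthogonal lines, because the representation $E$ sends totally positive elements of $\G$ to totally positive matrices. Let $F_k$ be increasing finite subsets of the circle with dense union. By the above, there are Hitchin circles $\Lambda_k$ passing through $\xi(F_k)$ in order. The lifts can be chosen to agree, because scalar products have constant sign on each circle. This sign is negative on $\Lambda_k$, hence also on $\Lambda$.

Let $p_k\in\Lambda_k$ converge to $p$. We may assume that $p_k$ lies between two points of $\xi(F_k)$ whose parameters tend to some $\theta$. Let $\theta_1,\dots,\theta_6$ be points of $\bigcup F_k$, distinct from each other and from $\theta$. By convexity, for large $k$ the sign of $\det(p_k,\xi(\theta_1),\dots,\xi(\theta_6))$ depends only on the cyclic order of $(\theta,\theta_1,\dots,\theta_6)$. It changes when $\theta_1$ crosses $\theta$. So $p$ lies in the span of $\xi(\theta),\xi(\theta_2),\dots,\xi(\theta_6)$, for all such choices. Hence $p$ is proportional to $\xi(\theta)$. The factor is positive, by the sign of the scalar products. So $\Lambda_k\to\Lambda$.
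\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
Let $\Lambda_k\to\Lambda$ be as in Lemma \ref{dense}, with $\Lambda_k=\partial\Sigma_k$. A convex curve generates $E$, so Proposition \ref{base} applies. A subsequence of the $\Sigma_k$ converges to a complete cyclic surface $\Sigma$ which spans $\Lambda$.

The frontier of $\Sigma$ consists of null rays of $\cone\Lambda$. Distinct points of $\Lambda$ have negative scalar product, so these rays belong to $\Lambda$. Conversely, let $\xi\in\Lambda$. Since $|\nabla\log U_\xi|\geq1$, the function $U_\xi$ tends to $0$ along a descending gradient line. This line accumulates at a ray of $\partial\Sigma$ orthogonal to $\xi$, which can only be $\xi$. So $\partial\Sigma=\Lambda$. Uniqueness is Theorem \ref{A}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{C}]
Let $\Sigma_k$ be the surface bounded by $\Lambda_k$. By Proposition \ref{base}, every subsequence has a further subsequence converging, for suitable base points, to a complete surface which spans $\Lambda$. By Theorem \ref{unique}, this surface depends only on $\Lambda$. By \eqref{two}, points of $\Sigma_k$ far from the base point are far in $\mathbf H$. So the whole sequence converges, smoothly on compact subsets of $\mathbf H$.

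Conversely, a complete surface $\Sigma$ is a limit of cocompact ones by Proposition \ref{approx}. Their frontiers subconverge to a set $\Lambda$ spanned by $\Sigma$. The orthogonal of $\Lambda$ lies in $P_3$, and so contains no non zero null vector.
\end{proof}

\begin{thebibliography}{99}
\bibitem{Bar10} D. Baraglia, \emph{$G_2$ geometry and integrable systems}, D.Phil. thesis, Oxford, arXiv:1002.1767.
\bibitem{Bar15} D. Baraglia, \emph{Cyclic Higgs bundles and the affine Toda equations}, Geom. Dedicata 174 (2015).
\bibitem{BH} Y. Benoist and D. Hulin, \emph{Cubic differentials and hyperbolic convex sets}, J. Differential Geom. 98 (2014).
\bibitem{BS} F. Bonsante and J.-M. Schlenker, \emph{Maximal surfaces and the universal Teichm\"uller space}, Invent. Math. 182 (2010).
\bibitem{CY75} S.-Y. Cheng and S.-T. Yau, \emph{Differential equations on Riemannian manifolds and their geometric applications}, Comm. Pure Appl. Math. 28 (1975).
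\bibitem{CY77} S.-Y. Cheng and S.-T. Yau, \emph{On the regularity of the Monge--Amp\`ere equation $\det(\partial^2u/\partial x_i\partial x_j)=F(x,u)$}, Comm. Pure Appl. Math. 30 (1977); \emph{Complete affine hypersurfaces I}, ibid. 39 (1986).
\bibitem{CTT} B. Collier, N. Tholozan and J. Toulisse, \emph{The geometry of maximal representations of surface groups into $\mathrm{SO}_0(2,n)$}, Duke Math. J. 168 (2019).
\bibitem{CT} B. Collier and J. Toulisse, \emph{Holomorphic curves in the 6-pseudosphere and cyclic surfaces}, Trans. Amer. Math. Soc. 377 (2024).
\bibitem{DW} D. Dumas and M. Wolf, \emph{Polynomial cubic differentials and convex polygons in the projective plane}, Geom. Funct. Anal. 25 (2015).
\bibitem{Eva} P. Evans, \emph{Polynomial almost-complex curves in $\hat{\mathbb S}^{2,4}$}, arXiv:2208.14409.
\bibitem{FG} V. Fock and A. Goncharov, \emph{Moduli spaces of local systems and higher Teichm\"uller theory}, Publ. Math. IH\'ES 103 (2006).
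\bibitem{GW} O. Guichard and A. Wienhard, \emph{Anosov representations: domains of discontinuity and applications}, Invent. Math. 190 (2012).
\bibitem{Hit} N. Hitchin, \emph{Lie groups and Teichm\"uller space}, Topology 31 (1992).
\bibitem{Lab06} F. Labourie, \emph{Anosov flows, surface groups and curves in projective space}, Invent. Math. 165 (2006).
\bibitem{Lab08} F. Labourie, \emph{Cross ratios, Anosov representations and the energy functional on Teichm\"uller space}, Ann. Sci. \'Ec. Norm. Sup\'er. 41 (2008).
\bibitem{Lab17} F. Labourie, \emph{Cyclic surfaces and Hitchin components in rank 2}, Ann. of Math. 185 (2017).
\bibitem{LMc} F. Labourie and G. McShane, \emph{Cross ratios and identities for higher Teichm\"uller--Thurston theory}, Duke Math. J. 149 (2009).
\bibitem{LT} F. Labourie and J. Toulisse, \emph{Quasicircles and quasiperiodic surfaces in pseudo-hyperbolic spaces}, Invent. Math. 233 (2023).
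\bibitem{LTW} F. Labourie, J. Toulisse and M. Wolf, \emph{Plateau problems for maximal surfaces in pseudo-hyperbolic spaces}, Ann. Sci. \'Ec. Norm. Sup\'er. 57 (2024).
\bibitem{LM} Q. Li and T. Mochizuki, \emph{Complete solutions of Toda equations and cyclic Higgs bundles over non-compact surfaces}, arXiv:2010.05401.
\bibitem{LZ} Q. Li and J. Zhang, \emph{Infinitesimal rigidity of cyclic surfaces and alternating surfaces}, arXiv:2605.10554.
\bibitem{Nie} X. Nie, \emph{Cyclic Higgs bundles and minimal surfaces in pseudo-hyperbolic spaces}, Adv. Math. 436 (2024).
\bibitem{RS} J. M. Riestenberg and P. Smillie, \emph{Harmonic maps to Hadamard spaces and a universal higher Teichm\"uller space}, arXiv:2511.11469.
\bibitem{SS} N. Sagman and P. Smillie, \emph{Unstable minimal surfaces in symmetric spaces of non-compact type}, arXiv:2208.04885.
\end{thebibliography}
\end{document}
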